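\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Un}{\mathrm{U}}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title{Complementary series and the unitary dual of real classical groups}
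\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An irreducible representation of $\Sp(2n,\R)$, $\Or(p,q)$ or $\Un(p,q)$ with real infinitesimal character is irreducibly induced from two pieces: a representation $\sigma$ of a smaller classical group with half-integral infinitesimal character, and a representation $\tau$ of a general linear group whose infinitesimal character has no half-integral coordinate. We prove a necessary and sufficient condition for unitarity, valid in every rank and for all $\tau$ and $\sigma$. The character of $\tau$ is a Laurent polynomial in the characters of twisted Speh representations. The condition is that its denominator be square-free and obey three combinatorial rules, in which $\sigma$ enters only through an $R$-group type invariant and a system of signs. This reduces the unitary dual of these groups to data attached to half-integral infinitesimal characters. In particular, in terms of these data, it determines all unitary representations whose half-integral part is special unipotent or lies in an Arthur packet.
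\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Background and goals}

The unitary dual of a real reductive group is expected to arise from unipotent representations of Levi subgroups by unitary induction, cohomological induction and complementary series \cite{Vog87}, \cite[\S1.2]{DMB}. Much is now known about the building blocks. Special unipotent representations of classical groups were constructed and proved unitary by Barbasch, Ma, Sun and Zhu \cite{BMSZ}. For quasi-distinguished dual orbits, Yu \cite{Yu} obtained them in all types by quantizing admissible orbit data, and deduced their unitarity from the Hodge-theoretic criterion of Davis and Mason-Brown \cite{DMB}. Adams, Ionov, Mason-Brown and Vogan \cite{AIMV} completed the proof that all Arthur packets of \cite{ABV} are unitary.

Complementary series are the least understood of the three operations. They need not be connected to a unitarily induced point. They can be arbitrarily long, and their inducing data can be far from unitary. The algorithm of \cite{ALTV} and the criterion of \cite{DV} decide the unitarity of any one representation, through its signature character or its Hodge filtration. They do not describe the answer for a family of groups of growing rank.

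The goal of this article is such a description for $\Sp(2n,\R)$, $\Or(p,q)$ and $\Un(p,q)$. We call a real number \emph{half-integral} if it lies in $\half\Z$. If a member of an Arthur packet has real infinitesimal character, then all coordinates of that character are half-integral. We determine exactly how the other coordinates of an arbitrary representation affect its unitarity. There is no assumption on the rank, on the lowest $K$-types, on the size of the exponents, or on the integrality relations among them.

We do not classify the unitary representations with half-integral infinitesimal character. In particular, we leave open whether those of good parity are all of Arthur type, a question raised in \cite{AM}. Invariants of the half-integral part appear as input in the main theorem.

\subsection{Summary of approach}\label{subsec:approach}

A Hermitian form is definite if and only if it is definite after unitary induction. We induce with a suitable product of Stein's complementary series. All constituents of the result are then complementary series induced from Speh representations with exponents less than $\half$. The list of these constituents is the Laurent expansion of the character in a cluster of twisted Speh representations.

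Next we omit one Speh representation from the product. A pole of order at least two along it produces a constituent that is not unitary. A simple pole produces constituents having exactly one exponent between $\half$ and $1$. These can be analyzed by crossing a single wall. This gives necessary conditions.

To see that the conditions suffice, we must show that the induced form has the same sign on all constituents. Each simple pole ties two constituents together. The main structural result, Theorem \ref{thm:main_structure}, says that an irreducible character with only simple poles is multiplicity free and is connected by these ties. It is proved by removing the Langlands factors of largest exponent and using intertwining operators for general linear groups.

\subsection{Previous work}

The unitary dual is known for general linear groups \cite{Vog86,Tad} and for complex classical groups \cite{Bar89}. For real classical groups of arbitrary rank, the closest result is Barbasch's classification of the spherical unitary dual of the split groups \cite{Bar10}. Necessary conditions for other minimal principal series of split groups are given in \cite{BCP}, and the generic spherical case is studied in \cite{Ciu}. For $\Un(n,2)$, see Knapp and Speh \cite{KSp} and the classification of Wong and Zhang \cite{WZ}. The parity condition (U3) below has its prototype in Barbasch's description of the generic spherical complementary series.

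For $p$-adic classical groups, the generic and the unramified unitary duals were found in \cite{LMT} and \cite{MT}. Atobe and M\'inguez \cite{AM} settled the good parity case, together with the complementary series whose exponents are less than $\half$. Lo \cite{Lo} treated purely bad parity.

Several ideas below are borrowed. Multiplying an unknown representation by Speh representations is Tadi\'c's method for $\GL_n$ \cite{Tad}. It is used for classical groups in \cite{LMT,MT,AM}, where the test by scalar intertwining operators also appears. The cluster algebra of Section \ref{sec:laurent} is of the kind studied by Hernandez and Leclerc \cite{HL10}. Section \ref{subsec:R} adapts arguments of Kang, Kashiwara, Kim and Oh \cite{KKKO15,KKKO18}, which were carried over to $p$-adic groups in \cite{LM} and related to Laurent expansions in \cite{KK}. We include the proofs in the archimedean setting.

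\subsection{Main results}\label{subsec:main}

Put $E=\R$ for $\Sp(2n,\R)$ and $\Or(p,q)$, and $E=\C$ for $\Un(p,q)$. Let $\nu=|\det|_E$, where $|z|_\C=z\bar z$. We write $\times$ and $\rtimes$ for normalized parabolic induction in general linear groups and in classical groups.

We define a graph $\Gamma$ and a function $k$ on its vertices.
\begin{itemize}
\item If $E=\C$, the vertices are the characters $\rho_j(z)=(z/|z|)^j$, $j\in\Z$. The edges join $\rho_j$ to $\rho_{j+1}$, and $k(\rho_j)=j$.
\item If $E=\R$, the vertices are the characters $\mathbf 1$ and $\sgn$ of $\GL_1(\R)$, and the discrete series $\delta_j$ of $\GL_2(\R)$ with infinitesimal character $(j/2,-j/2)$, $j\geq1$. The edges join $\delta_j$ to $\delta_{j+1}$, and join $\delta_1$ to both $\mathbf 1$ and $\sgn$. We set $k(\delta_j)=j$ and $k(\mathbf 1)=k(\sgn)=0$.
\end{itemize}
Let $V=\Gamma\times\Z_{\geq1}$. The \emph{level} of $v=(\rho,a)$ is $a$. Its \emph{neighbours} are $v^\pm=(\rho,a\pm1)$ and the $(\rho',a)$ with $\rho'$ adjacent to $\rho$. Here $v^-$ is omitted if $a=1$. Let $\partial v$ be the set of neighbours of $v$. The Speh representation $u_v$ is the Langlands quotient of
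\[
\rho\nu^{(a-1)/2}\times\rho\nu^{(a-3)/2}\times\dots\times\rho\nu^{(1-a)/2}.
\]

For $0<\alpha<\half$, let $\cC_\alpha$ be the category of representations of the groups $\GL_n(E)$ whose constituents have only Langlands factors $\rho\nu^t$ with $t\in\alpha+k(\rho)/2+\Z$. By Lemma \ref{lem:separation}, an irreducible representation of a classical group with real infinitesimal character can be written uniquely as
\begin{equation}\label{eq:decomp}
\pi=\Big(\prod_{0<\alpha<1/2}\tau_\alpha\Big)\rtimes\sigma .
\end{equation}
Here the product is finite, $\tau_\alpha\in\cC_\alpha$ is irreducible, and $\sigma$ is irreducible with half-integral infinitesimal character. The unitarity problem reduces to real infinitesimal character by \cite[Theorem 16.10]{Kna}.

\smallskip\noindent\emph{Invariants of $\tau_\alpha$.}
For $v=(\rho,a)$ put
\[
X_v=X_v^\alpha=u_v\nu^{t_v},\qquad
t_v=t_v^\alpha=\begin{cases}\alpha,& k(\rho)+a\text{ odd},\\ \alpha-\half,& k(\rho)+a\text{ even}.\end{cases}
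\]
Write $\beta\succ_v\alpha$ if $|t_v^\beta|>|t_v^\alpha|$. The class of an irreducible $\tau\in\cC_\alpha$ in the Grothendieck ring is a Laurent polynomial in the $X_v$ with nonnegative coefficients (Proposition \ref{prop:laurent}). We call $\tau$ \emph{square-free} if all exponents in this polynomial are at least $-1$. Let $D(\tau)$ be the set of $v$ for which $X_v$ occurs with a negative exponent. Let $n_{(\rho,a)}(\tau)$ be the number of Langlands factors $\rho\nu^t$ of $\tau$ with $a-1<2|t|<a$, and put
\[
g_v(\tau)=n_v(\tau)-n_{v^+}(\tau).
\]

\smallskip\noindent\emph{Invariants of $\sigma$.}
We identify finite subsets of $V$ with elements of $\F_2^{(V)}$. Let $\cU(\sigma)$ be the set of those $T$ for which $(\prod_{v\in T}u_v)\nu^s\rtimes\sigma$ is unitary for small $s>0$. Let $\cR(\sigma)$ be the set of those $T$ for which the standard intertwining operator of this family has scalar leading term at $s=0$. We show that $\cU(\sigma)$ is either empty, or $\cR(\sigma)$ is a group and $\cU(\sigma)$ is a coset of it. If $\sigma$ is unitary, for instance if it lies in an Arthur packet, then $\cU(\sigma)=\cR(\sigma)$.

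Suppose that $\cU(\sigma)\neq\varnothing$ and $\partial v\in\cR(\sigma)$. Proposition \ref{prop:basic} then defines a sign $\omega_\sigma(v)\in\F_2$, which records the unitary side of one wall. If $u_v\nu^{1/2}\rtimes\sigma$ is irreducible, then $\partial v\in\cR(\sigma)$ and $\omega_\sigma(v)=0$.

\begin{Thm}\label{thm:main}
The representation \eqref{eq:decomp} is unitary if and only if the following conditions hold.
\begin{enumerate}[label=\textup{(U\arabic*)}]
\item Every $\tau_\alpha$ is square-free.
\item The vector $\sum_\alpha g(\tau_\alpha)$, reduced modulo $2$, lies in $\cU(\sigma)$.
\item For every $\alpha$ and every $v\in D(\tau_\alpha)$, we have $\partial v\in\cR(\sigma)$ and
\[
\sum_{\beta\succ_v\alpha}g_v(\tau_\beta)\equiv\omega_\sigma(v)\pmod 2 .
\]
\item If $v\in D(\tau_\alpha)$ and $\beta\succ_v\alpha$, then no neighbour of $v$ lies in $D(\tau_\beta)$.
\end{enumerate}
\end{Thm}

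Conditions (U1) and (U4) do not involve $\sigma$. The sets $D(\tau_\alpha)$ and condition (U1) are determined by ordinary characters of general linear groups. They can also be computed directly from the Langlands data, by the following result (Theorems \ref{thm:generation} and \ref{thm:connected}).

\begin{Thm}\label{thm:main_structure}
The square-free representations in $\cC_\alpha$, together with their Laurent expansions, are generated from the monomials by two explicit operations. In the expansion of a square-free representation all coefficients equal $1$, and any two monomials are joined by a chain of links in the sense of Definition \ref{defi:link}.
\end{Thm}

In a natural range, the invariants of $\sigma$ drop out.

\begin{Cor}\label{cor:universal}
Suppose that $\sigma$ is unitary, and that $z\rtimes\sigma$ is unitary for every Langlands factor $z$ of every $\tau_\alpha$. Then $\pi$ is unitary if and only if \textup{(U1)} and \textup{(U4)} hold and all the sums in \textup{(U3)} are even.
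\end{Cor}

Section \ref{subsec:examples} makes this completely explicit for principal series of $\Un(p,q)$ in general position.

\subsection{Organization of the paper}

Section \ref{sec:prelim} recalls the facts that we use about Speh representations and Hermitian forms. Section \ref{sec:laurent} introduces Laurent expansions and relates them to intertwining operators. Square-free representations are analyzed in Section \ref{sec:squarefree}. Section \ref{sec:small} treats the complementary series that define the invariants of $\sigma$. The main theorem is proved in Section \ref{sec:unitarity}.

\subsection{Notation and conventions}

Representations are smooth admissible Fr\'echet representations of moderate growth and finite length. Subrepresentations are closed, and ``unitary'' means unitarizable. The class of $Y$ in the Grothendieck group is $[Y]$; we often drop the brackets in identities between classes. Constituents are counted with multiplicity. We write $\Z^{(V)}$ and $\F_2^{(V)}$ for the finitely supported functions on $V$, and $e_v$ for the standard basis. For $m\in\Z^{(V)}$ we put $X^m=\prod_vX_v^{m_v}$. A term indexed by a vertex of level $0$ is omitted.

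\section{Preliminaries}\label{sec:prelim}

\subsection{Basic settings}\label{subsec:basic}

For a representation $\tau$ of $\GL_n(E)$, put $\tau^*(g)=\tau({}^t\bar g^{-1})$. This operation reverses products and sends $u_v\nu^t$ to $u_v\nu^{-t}$. If $\tau$ is irreducible with real infinitesimal character, then $\tau^*$ is its Hermitian dual. In Grothendieck groups, $\times$ is commutative and
\begin{equation}\label{eq:flip}
[\tau\rtimes\pi]=[\tau^*\rtimes\pi].
\end{equation}

We write $L(\phi)$ for the irreducible representation of a general linear group whose multiset of Langlands factors is $\phi$, and $\phi(\tau)$ for the multiset attached to $\tau$. The Grothendieck ring of all the $\GL_n(E)$ is the polynomial ring in the Langlands factors. The representation $L(\phi+\phi')$ occurs exactly once in $L(\phi)\times L(\phi')$; see \cite{Tad,BR}. We call it the \emph{Langlands constituent}.

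We use the usual properties of standard intertwining operators \cite{KSt}, \cite[Chapter 10]{Wal}. They form nonzero meromorphic families. They are natural in the inducing representations, are compatible with induction in stages, and factor along minimal galleries of chambers. The operator across a wall is holomorphic and invertible at a parameter for which no root belonging to that wall is integral. We then call the wall \emph{non-integral}.

\subsection{Speh representations}

Put $\St(v,s)=u_v\nu^s\times u_v\nu^{-s}$. The following facts belong to the classification of the unitary dual of $\GL_n(E)$; see \cite{Vog86,Tad,BR}, and also \cite{CR} for (S3).
\begin{enumerate}[label=(S\arabic*)]
\item Any product of representations $u_v$ and $\St(v,s)$ with $0<s<\half$ is irreducible and unitary. For $\half<t<1$, the representation $\St(v,t)$ is irreducible and Hermitian, but is not unitary.
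\item The class of $u_v\nu^t$ is a prime element of the Grothendieck ring.
\item For $v=(\rho,a)$ and every $t$,
\begin{equation}\label{eq:T}
[u_v\nu^{t+1/2}]\,[u_v\nu^{t-1/2}]=[u_{v^+}\nu^t]\,[u_{v^-}\nu^t]+\prod_{\rho'\text{ adjacent to }\rho}[u_{(\rho',a)}\nu^t].
\end{equation}
\end{enumerate}

\subsection{Hermitian forms}

All forms are invariant. We use three standard principles.
\begin{enumerate}[label=(H\arabic*)]
\item Parabolic induction carries a nondegenerate Hermitian form to a nondegenerate Hermitian form. One is definite if and only if the other is. In particular, suppose that $\Sigma$ is unitary, $\pi$ is Hermitian and $\Sigma\rtimes\pi$ is irreducible. Then $\Sigma\rtimes\pi$ is unitary if and only if $\pi$ is.
\item Unitarity is constant on a connected family of irreducible Hermitian representations obtained by varying the exponents of the inducing data.
\item Suppose that $Y$ has a nondegenerate Hermitian form, and that its constituents are Hermitian and pairwise non-isomorphic. Then $Y$ is the orthogonal direct sum of its constituents.
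\end{enumerate}
For (H3), note that an isotropic irreducible subrepresentation $N$ would occur a second time, as $Y/N^\perp$.

\subsection{Separation of classes}

If $t\notin\half\Z$ is real, then exactly one of $\rho\nu^{t}$ and $\rho\nu^{-t}$ lies in some $\cC_\alpha$. The coordinates that $\cC_\alpha$ contributes to an infinitesimal character lie in $\pm\alpha+\Z$. Thus a root can be integral only if it belongs to a single $\cC_\alpha$ or to the half-integral part.

\begin{Lem}\label{lem:separation}
For irreducible $\tau_\alpha\in\cC_\alpha$ and irreducible $\sigma$ with half-integral infinitesimal character, the representation \eqref{eq:decomp} is irreducible. Every irreducible representation with real infinitesimal character has this form, with unique $\tau_\alpha$ and $\sigma$. It is Hermitian if and only if $\sigma$ is.
\end{Lem}

\begin{proof}
Write $\tau_\alpha$ and $\sigma$ as the images of the long intertwining operators $I_\alpha\to I_\alpha^{op}$ and $I_0\to I_0^{op}$ of their standard modules. Then \eqref{eq:decomp} is the image of
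\[
\Big(\prod I_\alpha\Big)\rtimes I_0\longrightarrow\Big(\prod I_\alpha^{op}\Big)\rtimes I_0^{op}.
\]
In the source, replace each Langlands factor $z$ of negative exponent by $z^*$, and sort the factors. This gives a standard module $I$. Its chamber and the chamber of the source are separated only by non-integral walls. The same holds for $I^{op}$ and the target. So the displayed map is identified, up to a nonzero scalar, with the long operator $I\to I^{op}$. Its image is therefore the Langlands quotient of $I$. Existence and uniqueness follow from the Langlands classification. The last assertion follows from uniqueness and \eqref{eq:flip}.
\end{proof}

\section{Laurent expansions}\label{sec:laurent}

In this section and the next we fix $\alpha$. Let $\cK$ be the Grothendieck ring of $\cC_\alpha$.

\subsection{The Laurent property}

For $v=(\rho,a)$, let $z_v$ be the unique $\rho\nu^t\in\cC_\alpha$ with $a-1<2|t|<a$. We say that $z_v$ has level $a$. Then $\cK=\Z[z_v:v\in V]$, and
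\[
\phi(X_{(\rho,a)})=z_{(\rho,1)}+\dots+z_{(\rho,a)}.
\]
For $m\geq0$ the representation $X^m\times(X^m)^*$ is irreducible by (S1). Hence $X^m$ is irreducible, and $g(X^m)=m$. In particular, the $X_v$ are algebraically independent.

Let $X_v'=u_v\nu^{t'}$, where $t'\in t_v+\Z$ and $|t'|=1-|t_v|$. By \eqref{eq:T},
\begin{equation}\label{eq:exchange}
X_vX_v'=X_{v^+}X_{v^-}\,(1+X^{y_v}),\qquad
y_v:=\sum_{\rho'\text{ adjacent to }\rho}e_{(\rho',a)}-e_{v^+}-e_{v^-}.
\end{equation}
The $y_v$ are linearly independent, since $-e_{v^+}$ is the only term of highest level in $y_v$. Also $y_v\equiv\partial v\pmod2$.

\begin{Prop}\label{prop:laurent}
Let $\tau\in\cC_\alpha$ be irreducible.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $[\tau]=\sum_mc_mX^m$, a finite sum with $c_m\in\Z_{\geq0}$ and $c_{g(\tau)}=1$.
\item If $c_m\neq0$, then $m=g(\tau)+\sum_vh_v(m)\,y_v$ for unique integers $h_v(m)$.
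\item For $j>0$, the coefficient of $X_v^{-j}$ in $[\tau]$ is divisible by $(1+X^{y_v})^j$.
\end{enumerate}
\end{Prop}

\begin{proof}
Orient the edges of $V$ so that, at a vertex with $k(\rho)+a$ odd, the edges from $v^\pm$ are incoming and the others are outgoing. This is the square product of $\Gamma$ and $A_\infty$. Mutation at all vertices of one parity reverses all arrows, and the resulting exchange relations are \eqref{eq:T}; see \cite{Kel}. Hence every class $[u_v\nu^t]\in\cK$, and in particular every $z_v$, is a cluster variable for the initial cluster $(X_v)$. Each of them involves only a finite part of the quiver.

The Laurent phenomenon \cite{FZ} says that a cluster variable is a Laurent polynomial over $\Z$ in every cluster. So $[\tau]$ is a Laurent polynomial in the initial cluster, and also in the cluster obtained by replacing one $X_v$ by $X'_v$. Comparing the two expansions by \eqref{eq:exchange} gives (iii).

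Choose $n\geq0$ such that $X^n[\tau]$ is a polynomial and $n+g(\tau)\geq0$. Distinct monomials are classes of distinct irreducible representations. So the $c_m$ are the multiplicities of the constituents of $X^n\times\tau$. The Langlands constituent is $X^{n+g(\tau)}$. This proves (i).

For (ii), grade the Laurent polynomials by $\Z^{(V)}/\sum_v\Z y_v$. Let $A$ and $B$ be the adjacency operators of $V$ in the level direction and in the $\Gamma$ direction. They commute. Consider two consecutive stages of the recursion \eqref{eq:T}, with degree functions $d'$ and $d$. If both are killed by $A-B$, then the next stage is homogeneous of degree $Ad-d'$, which is again killed by $A-B$. The initial cluster satisfies this hypothesis, so every $z_v$ is homogeneous. By positivity, the monomials of $\tau$ occur in its standard module. They therefore have the same degree as $X^{g(\tau)}$.
\end{proof}

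We call the $m$ with $c_m\neq0$ the \emph{monomials of $\tau$}. We say that $\tau$ is \emph{$v$-homogeneous} if $h_v$ vanishes on all its monomials. By (iii), such a $\tau$ has no pole along $X_v$.

We will use the following consequence of (S2). If $f\in\cK$ and all monomials of $f$ have $m_v\geq j\geq0$, then $X_v^j$ divides $f$ in $\cK$. Indeed, $X_v^j$ divides the product of $f$ with a monomial in the other variables, and the $X_w$ are distinct primes.

\subsection{Poles and links}

\begin{Lem}\label{lem:mutated}
Fix $v\in V$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $m\geq0$, $m_v=0$ and $j\geq0$, then $X^m\times (X_v')^j$ is irreducible.
\item Let $\tau$ be irreducible. Let $n\geq0$ satisfy $n_v=0$ and clear all denominators of $[\tau]$ other than $X_v$. Then every constituent of $X^n\times\tau$ is either a monomial or of the form in \textup{(i)}. A given $j>0$ occurs exactly when the coefficient of $X_v^{-j}$ in $[\tau]$ is nonzero.
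\end{enumerate}
\end{Lem}

\begin{proof}
(i) We may assume $j>0$. The class is a monomial times $(1+X^{y_v})^j$, and all its terms have a pole of order $j$ along $X_v$. The class of a constituent is a nonnegative partial sum of these terms, and is divisible by $(1+X^{y_v})^j$. So it contains both extreme terms. These have coefficient $1$, so there is only one constituent.

(ii) By Proposition \ref{prop:laurent}(iii), $X^n[\tau]$ is an integral combination of the listed classes. These are classes of distinct irreducible representations.
\end{proof}

\begin{defi}\label{defi:link}
Let $\tau$ be square-free and $v\in V$. By Lemma \ref{lem:mutated}, the sum of the terms of $[\tau]$ with $m_v=-1$ can be written uniquely as $\sum_m b_m(X^m+X^{m+y_v})$ with $b_m\in\Z_{\geq0}$. If $b_m>0$, we call $\{m,m+y_v\}$ a \emph{link at $v$}.
\end{defi}

Thus the links at $v$ correspond to the constituents with $j=1$ in Lemma \ref{lem:mutated}(ii). There is a link at $v$ exactly when $v\in D(\tau)$.

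\subsection{Intertwining operators for general linear groups}\label{subsec:R}

The next lemma is the archimedean form of a lemma in \cite{KKKO15}; compare \cite{LM}.

\begin{Lem}\label{lem:sandwich}
Let $Y_1,Y_2,Y_3$ be irreducible, and let $A\subset Y_1\times Y_2$ and $B\subset Y_2\times Y_3$ be subrepresentations. If $A\neq0$ and $A\times Y_3\subset Y_1\times B$, then $B=Y_2\times Y_3$. If $B\neq0$ and $Y_1\times B\subset A\times Y_3$, then $A=Y_1\times Y_2$.
\end{Lem}

\begin{proof}
Let $Y_i$ be a representation of $\GL_{n_i}(E)$. View the vectors of $Y_1\times Y_2\times Y_3$ as smooth functions, and restrict them to the lower right block $\GL_{n_2+n_3}(E)$. This maps $Y_1\times B$ into $Y_1\widehat\otimes B$.

Suppose $A\neq0$. The values at the identity of the functions in $A$ form a nonzero invariant subspace of the irreducible representation $Y_1\widehat\otimes Y_2$, so they are dense. The vectors of $A\times Y_3$ are the smooth sections of a bundle on a Grassmannian. The $\GL_{n_2+n_3}(E)$-orbit of the base point is a closed submanifold, and smooth sections extend from it. So the restrictions of the vectors of $A\times Y_3$ are dense in $Y_1\widehat\otimes(Y_2\times Y_3)$. This proves the first assertion. The second follows by applying $*$.
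\end{proof}

For an irreducible $\tau$, we identify the monomials of $X_v[\tau]$ with those of $[\tau]$. In this way $h_v$ is defined on the monomials of every constituent of $X_v\times\tau$.

\begin{Prop}\label{prop:extreme}
Let $\tau\in\cC_\alpha$ be irreducible and $v\in V$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Exactly one constituent of $X_v\times\tau$ contains monomials on which $h_v$ is maximal, and exactly one contains monomials on which $h_v$ is minimal. These two coincide only if $X_v\times\tau$ is irreducible.
\item The representation $X_v\times\tau$ is irreducible if and only if $\tau$ is $v$-homogeneous.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $X=X_v$. For a nonzero representation $Y$, let $o(Y)$ be the order of the pole at $s=0$ of the standard operator $X\nu^s\times Y\to Y\times X\nu^s$. Let $r_Y\colon X\times Y\to Y\times X$ be its leading coefficient. By naturality, a subquotient $Y'$ satisfies $o(Y')\leq o(Y)$, with equality exactly when $r_Y$ induces a nonzero map on $X\times Y'$. If $r_Y$ is an isomorphism, equality holds for all subquotients.

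\smallskip\noindent\emph{Step 1: a formula for $o$.}
Put $\ell(m)=\sum_wm_w\,o(X_w)$. Each $X\times X_w$ is irreducible, so each $r_{X_w}$ is an isomorphism. Hence for $n\geq0$, the map $r_{X^n}$ is an isomorphism and $o(X^n)=\ell(n)$.

Let $Z$ be irreducible. Then $r_{Z\times X^n}$ is $r_Z\times X^n$ followed by an isomorphism. It does not vanish on $X\times N$ for any nonzero subrepresentation $N\subset Z\times X^n$. Otherwise $X\times N\subset\ker(r_Z)\times X^n$, and Lemma \ref{lem:sandwich} would give $r_Z=0$. So
\begin{equation}\label{eq:osub}
o(N)=o(Z\times X^n)=o(Z)+\ell(n).
\end{equation}
Choose $n$ so that all constituents of $Z\times X^n$ are monomials. We find
\begin{equation}\label{eq:omax}
o(Z)=\max\{\ell(m): m\text{ is a monomial of }Z\}.
\end{equation}
If $X\times Z$ is irreducible, then $r_{Z\times X^n}$ is an isomorphism, so $\ell$ is constant on the monomials of $Z$. For $w\neq v$ this applies to $Z=X'_w$ by Lemma \ref{lem:mutated}(i). Hence $\ell(y_w)=0$ for $w\neq v$.

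\smallskip\noindent\emph{Step 2: socles.}
Since $X\times X$ is irreducible, $r_X$ is a scalar. So $r_{\tau\times X}$ is a nonzero multiple of $r_\tau\times X$. Let $N\subset\tau\times X$ be a nonzero subrepresentation. By naturality, $X\times N\subset r_\tau^{-1}(N)\times X$. Lemma \ref{lem:sandwich} shows that $N$ contains the image $N_0$ of $r_\tau$. Thus $N_0$ is the unique irreducible subrepresentation of $\tau\times X$, and it is a quotient of $X\times\tau$.

The image of $r_{\tau\times X}$ is $N_0\times X$. So every constituent $Z$ of $(\tau\times X)/N_0$ satisfies $o(Z)<o(\tau\times X)=o(N_0)$, by \eqref{eq:osub}. By \eqref{eq:omax}, $N_0$ is the only constituent containing monomials on which $\ell$ is maximal.

The same arguments apply to the operators $Y\times X\nu^{s}\to X\nu^{s}\times Y$. They give a linear function $\ell'$ with $\ell'(y_w)=0$ for $w\neq v$. They show that $X\times\tau$ has a unique irreducible subrepresentation $N_0'$, and that this is the only constituent containing monomials on which $\ell'$ is maximal.

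If $N_0\cong N_0'$, then this representation is both a subrepresentation and a quotient of $X\times\tau$, and it has multiplicity one. It is therefore a direct summand. Since the socle is irreducible, $X\times\tau$ is irreducible.

\smallskip\noindent\emph{Step 3: conclusion.}
Apply Step 2 to $X'_v$ in place of $\tau$. The product has two constituents, which are monomials differing by $y_v$. Hence $\ell(y_v)$ and $\ell'(y_v)$ are nonzero and have opposite signs. For general $\tau$, maximizing $\ell$ and $\ell'$ therefore means maximizing and minimizing $h_v$, in some order. This proves (i) and the ``if'' part of (ii). The ``only if'' part follows from the end of Step 1.
\end{proof}

\section{Square-free representations}\label{sec:squarefree}

\subsection{The top level}

The functions $h_v$ need not be bounded in terms of the order of the poles. We show that they are so bounded just below the top level.

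\begin{Lem}\label{lem:top}
Let $\tau$ be irreducible, with Langlands factors of level at most $b$. Let $m$ be a monomial of $\tau$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $m_w=0$ if $w$ has level greater than $b$, and $0\leq m_w\leq n_w(\tau)$ if $w$ has level $b$.
\item If $w$ has level $b\geq2$, then $h_w(m)=0$ and $h_{w^-}(m)=n_w(\tau)-m_w$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $F_c$ be the field generated by the $X_v$ of level at most $c$. For $u_{(\rho,a)}\nu^t\in\cC_\alpha$, put $c=a+\lfloor2|t|\rfloor$. We claim that
\[
[u_{(\rho,a)}\nu^t]\in F_{c-1}+F_{c-1}X_{(\rho,c)}.
\]
This is clear if $|t|<\half$. Otherwise, solve \eqref{eq:T} for this class in terms of classes with smaller $\lfloor 2|t|\rfloor$. One of those has vertex $(\rho,a+1)$ and the same value of $c$, and it enters linearly. The others have smaller $c$. The claim follows by induction.

The case $a=1$ gives (i) for the standard module of $\tau$, and hence for $\tau$ by positivity. Now $g_w(\tau)=n_w(\tau)$ in levels at least $b$, and $-e_{v^+}$ is the only term of highest level in $y_v$. So (ii) follows from (i) by descending induction on the level.
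\end{proof}

Fix a vertex $w$ of level $b\geq2$, and put $v=w^-$. Let $\cK_b\subset\cK$ be the subring generated by the Langlands factors of level at most $b$. Let $\cK(w)\subset\cK_b$ be the subring generated by those other than $z_w$. By Lemma \ref{lem:top}(i), applied to the monomial $g$ of each constituent of a standard module, these subrings are spanned by the irreducible classes that they contain.

By Lemma \ref{lem:top}(ii) and Proposition \ref{prop:extreme}(ii), multiplication by $X_w$ preserves irreducibility in $\cK_b$, and multiplication by $X_v$ preserves irreducibility in $\cK(w)$. This has the following consequence.
\begin{enumerate}[label=($\ast$)]
\item The ideals $X_w\cK_b$ and $X_v\cK(w)$ are spanned by irreducible classes. If an irreducible class lies in one of them, its quotient by $X_w$, respectively $X_v$, is irreducible.
\end{enumerate}
Finally, put $B_w=X_vz_w-X_w$. The Langlands constituent $X_w$ of $X_v\times z_w$ contains all the monomials with $m_w=1$, by Proposition \ref{prop:extreme}(i). Hence $B_w\in\cK(w)$.

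\subsection{Generation and connectedness}

An irreducible representation all of whose Langlands factors have level $1$ is a monomial, so it is square-free. All other square-free representations are described by the next theorem.

\begin{Thm}\label{thm:generation}
Let $\tau$ be irreducible, and let $z_w$ be a Langlands factor of $\tau$ of maximal level $b\geq2$. Put $r=n_w(\tau)$ and $v=w^-$. Then $\tau$ is square-free if and only if one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $\phi(\tau)=r\phi(X_w)+\phi(P)$ for a square-free $P\in\cK(w)$. In this case $[\tau]=X_w^r[P]$.
\item We have $\phi(\tau)=(r-1)\phi(X_w)+z_w+\phi(P)$, where $P\in\cK(w)$ is square-free and not divisible by $X_v$, and there is a square-free $Q\in\cK(w)$ with $[Q]\equiv B_w[P]\pmod{X_v}$. In this case $v\in D(\tau)$ and
\begin{equation}\label{eq:split}
X_v[\tau]=X_w^r[P]+X_w^{r-1}[Q].
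\end{equation}
\end{enumerate}
\end{Thm}

\begin{proof}
In case (a), $X_w^r\times P$ is irreducible, so it equals $\tau$ and is square-free.

We next study $\tau$ when $\phi(\tau)=(r-1)\phi(X_w)+z_w+\phi(P)$ for an arbitrary irreducible $P\in\cK(w)$ not divisible by $X_v$. Then $\tau$ is a constituent of $X_w^{r-1}\times z_w\times P$, so its monomials have $m_w\in\{r-1,r\}$. Equivalently, $h_v\in\{0,1\}$. The Langlands constituent of $X_v\times\tau$ is $X_w^r\times P$. It is not divisible by $X_v$, so it is not the only constituent. By Proposition \ref{prop:extreme}(i) there is exactly one more, and it consists of the monomials with $m_w=r-1$. By ($\ast$) it equals $X_w^{r-1}\times Q'$ with $Q'\in\cK(w)$ irreducible. Thus
\begin{equation}\label{eq:split2}
X_v[\tau]=X_w^r[P]+X_w^{r-1}[Q'].
\end{equation}
Since $X_v$ does not divide $P$, this shows that $v\in D(\tau)$. Since $X_w\equiv-B_w\pmod{X_v}$, it also gives $[Q']\equiv B_w[P]\not\equiv0\pmod{X_v}$.

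Now assume (b). Then $Q$ and $Q'$ are congruent and nonzero modulo $X_v$, so $Q=Q'$ by ($\ast$). Neither $P$ nor $Q$ has a pole along $X_v$. Hence \eqref{eq:split2} shows that $\tau$ is square-free.

Conversely, assume that $\tau$ is square-free. Put $d=1$ if $v\in D(\tau)$, and $d=0$ otherwise. By Lemma \ref{lem:top}, $0\leq h_v\leq r$ on the monomials of $\tau$. Let $f$ be the sum of the terms of $[\tau]$ with $h_v=0$.

Put $\tau_0=\tau$, and let $\tau_{i+1}$ be the constituent of $X_v\times\tau_i$ that contains the monomials with $h_v=0$. By Proposition \ref{prop:extreme}, the maximum of $h_v$ drops at each step until it reaches $0$. Hence $[\tau_r]=X_v^rf$. Since $f$ contains the monomial $g(\tau)$, the representation $\tau_r$ is the Langlands constituent of $X_v^r\times\tau$.

All monomials of $\tau_r$ have $m_w=r$ and $m_v\geq r-d$. By ($\ast$),
\[
\tau_r\cong X_w^r\times X_v^{r-d}\times P
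\]
for an irreducible $P\in\cK(w)$. Here $[P]=X_v^dX_w^{-r}f$, so $P$ is square-free. Comparing Langlands factors gives
\[
\phi(\tau)+d\,\phi(X_v)=r\phi(X_w)+\phi(P).
\]
If $d=0$, this is case (a). If $d=1$, it is the formula for $\phi(\tau)$ in (b). In that case $P$ is not divisible by $X_v$, since otherwise (a) would hold and $\tau$ would have no pole along $X_v$. So \eqref{eq:split2} applies. It shows that $Q=Q'$ is square-free and satisfies the required congruence.
\end{proof}

\begin{Rem}\label{rem:algorithm}
Theorem \ref{thm:generation} decides from the Langlands data whether $\tau$ is square-free. If it is, the theorem also computes its Laurent expansion, without Kazhdan--Lusztig polynomials. Indeed, $\phi(P)$ is determined by $\phi(\tau)$. There are finitely many candidates for $Q$, because its infinitesimal character is known. The congruence can be read off from Laurent expansions. The factors of level $b$ in $P$ and $Q$ are among those of $\tau$ other than $z_w$, so the recursion terminates.
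\end{Rem}

\begin{Thm}\label{thm:connected}
Let $\tau$ be square-free. Then all coefficients of its Laurent expansion equal $1$, and any two of its monomials are joined by a chain of links.
\end{Thm}

\begin{proof}
We use induction on the sum of the coefficients, and then on the number of Langlands factors. The assertion is clear for a monomial. In case (a) of Theorem \ref{thm:generation} it follows from the assertion for $P$.

In case (b), the assertion holds for $P$ and $Q$. The two terms on the right of \eqref{eq:split} have no monomial in common, since their exponents at $w$ differ. So all coefficients of $\tau$ equal $1$. Neither $P$ nor $Q$ has links at $v$ or $w$. By the uniqueness in Definition \ref{defi:link}, their links give links of $\tau$. Hence the monomials with $h_v=0$ are connected, and so are those with $h_v=1$. Since $v\in D(\tau)$, there is a link at $v$, and it joins the two sets.
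\end{proof}

\begin{Cor}\label{cor:D}
Let $\tau$ be square-free. Its monomials lie in $g(\tau)+\sum_{v\in D(\tau)}\Z y_v$. Moreover, $v\in D(\tau)$ if and only if $X_v\times\tau$ is reducible.
\end{Cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm:connected}. It shows that $\tau$ is $v$-homogeneous exactly when $v\notin D(\tau)$. Now apply Proposition \ref{prop:extreme}(ii).
\end{proof}

\section{Complementary series with exponents less than one}\label{sec:small}

In this section $\sigma$ is an irreducible Hermitian representation with half-integral infinitesimal character.

\subsection{Exponents less than \texorpdfstring{$\half$}{1/2}}

A \emph{list} is a finite multiset $\bc$ of pairs $(v_i,s_i)$ with $v_i\in V$ and $0<s_i<\half$. Put
\[
I(\bc)=\Big(\prod_iu_{v_i}\nu^{s_i}\Big)\rtimes\sigma,\qquad T(\bc)=\sum_ie_{v_i}\in\F_2^{(V)}.
\]
Each $u_{v_i}\nu^{s_i}$ equals $X^\alpha_{v_i}$ or $(X^\alpha_{v_i})^*$ for a unique $\alpha$. By \eqref{eq:flip} and Lemma \ref{lem:separation}, $I(\bc)$ is irreducible and Hermitian.

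\begin{Lem}\label{lem:small}
The representation $I(\bc)$ is unitary if and only if $T(\bc)\in\cU(\sigma)$.
\end{Lem}

\begin{proof}
By (H2), unitarity does not depend on the $s_i$. If $v_i=v_j$, we may take $s_i=s_j$. The two factors can then be replaced by $\St(v_i,s_i)$, and removed by (H1). We repeat this until the $v_i$ are distinct.
\end{proof}

For a finite subset $T\subset V$, put $U_T=\prod_{v\in T}u_v$. This is an irreducible unitary representation with $U_T^*\cong U_T$. For a representation $\pi$ of a classical group, let $J_\pi(s)\colon U_T\nu^s\rtimes\pi\to U_T\nu^{-s}\rtimes\pi$ be the standard intertwining operator, multiplied by the power of $s$ that makes it holomorphic and nonzero at $s=0$. By definition, $T\in\cR(\sigma)$ if $J_\sigma(0)$ is a scalar.

\begin{Lem}\label{lem:scalar}
Let $\pi=\tau\rtimes\sigma$ be as in \eqref{eq:decomp}, with $\tau=\prod\tau_\alpha$.
\begin{enumerate}[label=\textup{(\roman*)}]
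\item Let $T\in\cR(\sigma)$. For small $s>0$, the representation $U_T\nu^s\rtimes\pi$ is unitary if and only if $\pi$ is.
\item If $\pi$ is unitary and $U_T\nu^s\rtimes\pi$ is unitary for small $s>0$, then $T\in\cR(\sigma)$.
\item If $\cU(\sigma)\neq\varnothing$, then $\cR(\sigma)$ is a group and $\cU(\sigma)$ is a coset of it.
\end{enumerate}
\end{Lem}

\begin{proof}
By Lemma \ref{lem:separation}, $U_T\nu^s\rtimes\pi$ is irreducible for small $s>0$. We have a factorization
\[
J_\pi(s)=R'(s)\circ(\tau\rtimes J_\sigma(s))\circ R(s),
\]
where $R(s)$ moves $U_T\nu^s$ past $\tau$ and $R'(s)$ moves $U_T\nu^{-s}$ back. At $s=0$ these two operators cross only non-integral walls. So they are invertible, and $R'(0)R(0)$ is a scalar. Hence $J_\pi(0)$ is a scalar if and only if $J_\sigma(0)$ is.

Work in the compact picture, and let $\langle\ ,\ \rangle$ be the form induced from $U_T$ and $\pi$. For small $s>0$, the form $\langle J_\pi(s)\,\cdot\,,\cdot\rangle$ is a nonzero complex multiple of the Hermitian form on $U_T\nu^s\rtimes\pi$.

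(i) If $J_\pi(0)$ is a scalar, these forms can be rescaled to a continuous family of nondegenerate Hermitian forms, equal to $\langle\ ,\ \rangle$ at $s=0$. The signature is constant on each $K$-isotypic subspace. Now apply (H1).

(ii) Here we may take $\langle\ ,\ \rangle$ positive definite. The operator $J_\pi(-s)^\dagger J_\pi(s)$ is an endomorphism of $U_T\nu^s\rtimes\pi$, so it is a scalar for small $s>0$. Letting $s\to0$, we see that $J_\pi(0)$ is a nonzero multiple of an isometry. It is also a limit of complex multiples of positive operators. Hence it is a scalar.

(iii) Apply (i) and (ii) to $\pi=I(\bc)$, and use Lemma \ref{lem:small}. We obtain $\cU(\sigma)+\cR(\sigma)\subset\cU(\sigma)$ and $\cU(\sigma)+\cU(\sigma)\subset\cR(\sigma)$.
\end{proof}

\subsection{Exponents between \texorpdfstring{$\half$}{1/2} and 1}

Let $v\in V$ and $\half<t<1$, and let $\bc$ be a list that does not contain $(v,1-t)$. Then $u_v\nu^t$ is $X'_v$ or $(X_v')^*$ in some class $\alpha$. By Lemmas \ref{lem:mutated}(i) and \ref{lem:separation}, the representation $(u_v\nu^t)^j\rtimes I(\bc)$ is irreducible and Hermitian for every $j\geq0$.

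\begin{Lem}\label{lem:double}
If $j\geq2$, then $(u_v\nu^t)^j\rtimes I(\bc)$ is not unitary.
\end{Lem}

\begin{proof}
It is isomorphic to $\St(v,t)\rtimes\big((u_v\nu^t)^{j-2}\rtimes I(\bc)\big)$. The form on $\St(v,t)$ is indefinite by (S1), so the induced form is indefinite.
\end{proof}

For $j=1$ we put
\[
T_v(\bc)=T(\bc)+e_v+e_{v^+}+e_{v^-},\qquad
\kappa(v,t;\bc)=\#\{i: v_i=v,\ s_i>1-t\}\bmod 2.
\]
Note that $e_v+e_{v^+}+e_{v^-}\equiv g(X_v')\pmod 2$.

\begin{Prop}\label{prop:basic}
If $\cU(\sigma)\neq\varnothing$ and $\partial v\in\cR(\sigma)$, there is a unique $\omega_\sigma(v)\in\F_2$ with the following property. For all $t$ and $\bc$ as above, $u_v\nu^t\rtimes I(\bc)$ is unitary if and only if
\[
T_v(\bc)\in\cU(\sigma)\qquad\text{and}\qquad\kappa(v,t;\bc)=\omega_\sigma(v).
\]
If $\cU(\sigma)=\varnothing$ or $\partial v\notin\cR(\sigma)$, then $u_v\nu^t\rtimes I(\bc)$ is never unitary.
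\end{Prop}

\begin{proof}
By (H2), we may vary $t$ and the $s_i$, provided that no $s_i$ with $v_i=v$ crosses $1-t$. As in Lemma \ref{lem:small}, we may remove two entries with the same vertex, provided that they lie on the same side of $1-t$ when that vertex is $v$. Hence unitarity depends only on $v$, $T_v(\bc)$ and $\kappa$.

Suppose that the representation is unitary, and induce it with $\St(v,1-t)$. By \eqref{eq:exchange} the result has two constituents. They have the form $I(\bc')$, with $T(\bc')$ equal to $T_v(\bc)$ and to $T_v(\bc)+\partial v$. Both are unitary. By Lemmas \ref{lem:small} and \ref{lem:scalar}(iii), $T_v(\bc)\in\cU(\sigma)$ and $\partial v\in\cR(\sigma)$.

Conversely, let $T_0\in\cU(\sigma)$ and $\partial v\in\cR(\sigma)$. We claim that exactly one value of $\kappa$ gives unitary representations with $T_v(\bc)=T_0$. Choose a list $\bc'$ with small exponents such that $\bc=\bc'+(v,s)$ has $T_v(\bc)=T_0$. For $s$ near $1-t$, consider the family
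\[
Y_s=u_v\nu^t\times u_v\nu^{-s}\rtimes I(\bc').
\]
It has $\kappa=0$ for $s<1-t$ and $\kappa=1$ for $s>1-t$. At $s=1-t$ it has two constituents, whose parity vectors are $T_0$ and $T_0+\partial v$. Both are unitary by Lemma \ref{lem:small}.

The form on $Y_s$ is given by the operator
\[
u_v\nu^t\times u_v\nu^{-s}\longrightarrow u_v\nu^{-s}\times u_v\nu^t,
\]
followed by an operator that crosses only non-integral walls. Up to a twist, the displayed operator gives the form on $\St(v,(t+s)/2)$. So the Jantzen filtration of $Y_{1-t}$ is induced from that of $\St(v,\half)$. When the parameter crosses the reducibility point, the form changes sign exactly on the odd Jantzen layers \cite[\S3]{Vog84}. By (S1), the form on Stein's family is definite on one side of $\half$ and indefinite on the other. So its two constituents lie in layers of opposite parity. The same then holds for $Y_{1-t}$. Since both constituents of $Y_{1-t}$ are unitary, $Y_s$ is unitary on exactly one side. This proves the claim.

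It remains to see that this value of $\kappa$ does not depend on $T_0$. Two choices of $T_0$ differ by some $T\in\cR(\sigma)$. Inducing with $U_T\nu^s$ for small $s>0$ changes $T_v(\bc)$ by $T$ and does not change $\kappa$. It preserves unitarity by Lemma \ref{lem:scalar}(i).
\end{proof}

\begin{Rem}\label{rem:omega}
Suppose that $\cU(\sigma)\neq\varnothing$ and that $u_v\nu^{1/2}\rtimes\sigma$ is irreducible. Choose a list $\bc$ with small exponents and with $T(\bc)+e_v\in\cU(\sigma)$. By Lemma \ref{lem:separation}, $u_v\nu^t\rtimes I(\bc)$ stays irreducible as $t$ crosses $\half$. It is unitary for $t<\half$, hence also just beyond. Therefore $\partial v\in\cR(\sigma)$ and $\omega_\sigma(v)=0$.
\end{Rem}

\section{The unitarity criterion}\label{sec:unitarity}

\subsection{Proof of the main theorem}

Let $\pi$ be as in \eqref{eq:decomp}. If $\sigma$ is not Hermitian, then by Lemma \ref{lem:separation}, $\pi$ is not unitary and $\cU(\sigma)$ is empty. So the theorem holds in that case. From now on $\sigma$ is Hermitian.

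Let $d_v^\alpha\geq0$ be the order of the pole of $[\tau_\alpha]$ along $X^\alpha_v$. Put
\[
\Sigma=\prod_{\alpha,v}\St(v,|t_v^\alpha|)^{d_v^\alpha},
\]
and let $\Sigma_{\alpha,v}$ be the same product with the factor indexed by $(\alpha,v)$ omitted. These representations are irreducible and unitary by (S1). By \eqref{eq:flip}, inducing with $\St(v,|t_v^\alpha|)$ has the same effect on the class of $\pi$ as multiplying $[\tau_\alpha]$ by $(X^\alpha_v)^2$.

A \emph{configuration} is a family $\mathbf m=(m^\alpha)$, where $m^\alpha$ is a monomial of $\tau_\alpha$. Put
\[
T(\mathbf m)=\sum_\alpha m^\alpha\bmod2,\qquad
\kappa_{\alpha,v}(\mathbf m)=\sum_{\beta\succ_v\alpha}m_v^\beta\bmod 2 .
\]
Lemmas \ref{lem:separation} and \ref{lem:mutated} give the following description of constituents.
\begin{enumerate}[label=(C\arabic*)]
\item The constituents of $\Sigma\rtimes\pi$ are pairwise non-isomorphic representations $\Pi(\mathbf m)$, indexed by the configurations. The multiplicity of $\Pi(\mathbf m)$ is the product of the coefficients of the $m^\alpha$. We have $\Pi(\mathbf m)=I(\bc)$ with $T(\bc)=T(\mathbf m)$.
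\item If $d^\alpha_v\geq2$, then $\Sigma_{\alpha,v}\rtimes\pi$ has a constituent as in Lemma \ref{lem:double}, with $t=1-|t_v^\alpha|$.
\item Suppose that $\tau_\alpha$ is square-free and that $\{m^\alpha,m^\alpha+y_v\}$ is a link at $v$. Let $\mathbf m'$ be obtained from $\mathbf m$ by replacing $m^\alpha$ with $m^\alpha+y_v$. Then $\Sigma_{\alpha,v}\rtimes\pi$ has a constituent
\[
Y=u_v\nu^t\rtimes I(\bc),\qquad t=1-|t_v^\alpha|,
\]
with $T_v(\bc)=T(\mathbf m)$ and $\kappa(v,t;\bc)=\kappa_{\alpha,v}(\mathbf m)$. The constituents of $\St(v,|t_v^\alpha|)\rtimes Y$ are $\Pi(\mathbf m)$ and $\Pi(\mathbf m')$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Necessity.} Suppose that $\pi$ is unitary. Then all constituents of $\Sigma\rtimes\pi$ and of the $\Sigma_{\alpha,v}\rtimes\pi$ are unitary. By (C2) and Lemma \ref{lem:double}, (U1) holds. Applying (C1) and Lemma \ref{lem:small} to the configuration $(g(\tau_\alpha))$ gives (U2).

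Let $v\in D(\tau_\alpha)$, and fix a link of $\tau_\alpha$ at $v$. By (C3) and Proposition \ref{prop:basic}, $\partial v\in\cR(\sigma)$, and
\begin{equation}\label{eq:kappa}
\kappa_{\alpha,v}(\mathbf m)=\omega_\sigma(v)
\end{equation}
for every choice of the monomials $m^\beta$ with $\beta\neq\alpha$. The choice $m^\beta=g(\tau_\beta)$ gives (U3). Suppose that $\beta\succ_v\alpha$ and that a neighbour $w$ of $v$ lies in $D(\tau_\beta)$. The two ends of a link of $\tau_\beta$ at $w$ have exponents at $v$ that differ by $1$. This contradicts \eqref{eq:kappa}, so (U4) holds.

\smallskip\noindent\emph{Sufficiency.} Assume (U1)--(U4), and let $\mathbf m$ be any configuration. By Corollary \ref{cor:D},
\[
m^\beta\in g(\tau_\beta)+\sum_{w\in D(\tau_\beta)}\Z y_w\qquad\text{for every }\beta.
\]
Hence (U2), (U3) and Lemma \ref{lem:scalar}(iii) give $T(\mathbf m)\in\cU(\sigma)$. If $v\in D(\tau_\alpha)$ and $\beta\succ_v\alpha$, then (U4) gives $m_v^\beta=g_v(\tau_\beta)$. So \eqref{eq:kappa} holds by (U3). It follows from Lemma \ref{lem:small} and Proposition \ref{prop:basic} that every $\Pi(\mathbf m)$ is unitary, and so is every $Y$ in (C3).

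Fix a nondegenerate Hermitian form on $\pi$, and give $\Sigma\rtimes\pi$ and $\Sigma_{\alpha,v}\rtimes\pi$ the induced forms. By Theorem \ref{thm:connected}, $\Sigma\rtimes\pi$ is multiplicity free. Hence so is each $\Sigma_{\alpha,v}\rtimes\pi$. By (H3), all these representations are orthogonal direct sums of their constituents. The form is definite on each $\Pi(\mathbf m)$, say of sign $\epsilon(\mathbf m)$.

In the situation of (C3), $Y$ is an orthogonal summand of $\Sigma_{\alpha,v}\rtimes\pi$ on which the form is definite. By induction in stages, $\St(v,|t_v^\alpha|)\rtimes Y$ is a summand of $\Sigma\rtimes\pi$ on which the form is definite. Hence $\epsilon(\mathbf m)=\epsilon(\mathbf m')$. By Theorem \ref{thm:connected}, any two configurations are joined by a chain of such steps. So $\epsilon$ is constant, and the form on $\Sigma\rtimes\pi$ is definite. By (H1), $\pi$ is unitary.
\end{proof}

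\begin{proof}[Proof of Corollary \ref{cor:universal}]
Since $\sigma$ is unitary, $\cU(\sigma)=\cR(\sigma)$. Apply Theorem \ref{thm:main} to each $z\rtimes\sigma$. It gives $g(z)\in\cR(\sigma)$. It also gives $\partial v\in\cR(\sigma)$ and $\omega_\sigma(v)=0$ for all $v\in D(z)$.

Now $g(\tau_\alpha)$ is the sum of the $g(z)$ over the Langlands factors of $\tau_\alpha$, so (U2) holds. The monomials of $\tau_\alpha$ occur in its standard module, so $D(\tau_\alpha)$ lies in the union of the $D(z)$. Hence (U3) says exactly that the sums are even.
\end{proof}

\subsection{Principal series of indefinite unitary groups}\label{subsec:examples}

Let $E=\C$, and let $\mathbf 1_N$ be the trivial representation of the compact group $\Un(N)$. We recall two classical facts. The representation $\rho_j\nu^t\rtimes\mathbf 1_N$ of $\Un(N+1,1)$ is irreducible and unitary for $2|t|<N+1-|j|$ \cite{Kra}. The representation $u_{(\rho_i,a)}\nu^{t'}\times\rho_j\nu^t$ is reducible exactly when $2|t-t'|-|i-j|-a-1\in2\Z_{\geq0}$ \cite{HoL}.

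Taking $N$ large in the first fact, we see from Theorem \ref{thm:main} that every $z_w$ is square-free. By the second fact and Corollary \ref{cor:D},
\begin{equation}\label{eq:Darc}
D(z_{(\rho_j,b)})=\{(\rho_i,a):|i-j|+a<b\},\qquad g(z_{(\rho_j,b)})=e_{(\rho_j,b)}-e_{(\rho_j,b-1)}.
\end{equation}
Consider the principal series
\[
\rho_{j_1}\nu^{t_1}\times\dots\times\rho_{j_q}\nu^{t_q}\rtimes\mathbf 1_{p-q}
\]
of $\Un(p,q)$, where $0<2t_i<p-q+1-|j_i|$, no $t_i$ is half-integral, and the factors belong to distinct classes $\alpha$. Corollary \ref{cor:universal} and \eqref{eq:Darc} decide its unitarity by explicit inequalities and parities, for all $q$ and all $j_i$. When several factors belong to one class, the unitarity of the Langlands quotient is decided in the same way after applying Theorem \ref{thm:generation}.

\begin{Ex}
Take all $j_i=0$, and let $\alpha_i$ be the distance from $t_i$ to $\Z$. By \eqref{eq:Darc}, the $i$-th factor has $(\rho_0,1)$ in its denominator exactly when $t_i>\half$, and has $(\rho_0,2)$ in its denominator exactly when $t_i>1$. Its vector $g$ is odd at $(\rho_0,1)$ exactly when $t_i<1$. So the spherical principal series is unitary if and only if both of the following hold:
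\begin{enumerate}[label=(\roman*)]
\item for every $i$ with $t_i>\half$, the number of $l$ with $t_l<1$ and $\alpha_l>\alpha_i$ is even;
\item if $t_l>1$, then $\alpha_l<\alpha_i$ for every other $i$ with $t_i>\half$.
\end{enumerate}
In particular, at most one exponent exceeds $1$. For $q=2$ and $t_1<t_2$, the conditions say that $n+t_1<t_2<n+1-t_1$ for some integer $n\geq0$. These are the triangles found by Knapp and Speh \cite{KSp}.
\end{Ex}

\begin{thebibliography}{KKKO18}

\bibitem[ABV]{ABV} J. Adams, D. Barbasch and D. Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. 104, Birkh\"auser, 1992.

\bibitem[AIMV]{AIMV} J. Adams, A. Ionov, L. Mason-Brown and D. Vogan, \emph{The unitarity of Arthur packets for real reductive groups}, arXiv:2606.01609.

\bibitem[ALTV]{ALTV} J. Adams, M. van Leeuwen, P. Trapa and D. Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque 417 (2020).

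\bibitem[AM]{AM} H. Atobe and A. M\'inguez, \emph{Unitary dual of $p$-adic split $\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.

\bibitem[BR]{BR} A. I. Badulescu and D. Renard, \emph{Unitary dual of $\mathrm{GL}(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compos. Math. 146 (2010), 1115--1164.

\bibitem[Ba89]{Bar89} D. Barbasch, \emph{The unitary dual for complex classical Lie groups}, Invent. Math. 96 (1989), 103--176.

\bibitem[Ba10]{Bar10} D. Barbasch, \emph{The unitary spherical spectrum for split classical groups}, J. Inst. Math. Jussieu 9 (2010), 265--356.

\bibitem[BCP]{BCP} D. Barbasch, D. Ciubotaru and A. Pantano, \emph{Unitarizable minimal principal series of reductive groups}, Contemp. Math. 472 (2008), 63--136.

\bibitem[BMSZ]{BMSZ} D. Barbasch, J.-J. Ma, B. Sun and C.-B. Zhu, \emph{Special unipotent representations of real classical groups: construction and unitarity}, arXiv:1712.05552.

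\bibitem[CR]{CR} G. Chenevier and D. Renard, \emph{Characters of Speh representations and Lewis Caroll identity}, Represent. Theory 12 (2008), 447--452.

\bibitem[Ci]{Ciu} D. Ciubotaru, \emph{Generic spherical unitary dual for Chevalley groups over local fields}, arXiv:2608.05767.

\bibitem[DMB]{DMB} D. Davis and L. Mason-Brown, \emph{Hodge theory, intertwining functors, and the Orbit Method for real reductive groups}, arXiv:2503.14794.

\bibitem[DV]{DV} D. Davis and K. Vilonen, \emph{Unitary representations of real groups and localization theory for Hodge modules}, arXiv:2309.13215.

\bibitem[FZ]{FZ} S. Fomin and A. Zelevinsky, \emph{Cluster algebras I: Foundations}, J. Amer. Math. Soc. 15 (2002), 497--529.

\bibitem[HeL]{HL10} D. Hernandez and B. Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. 154 (2010), 265--341.

\bibitem[HoL]{HoL} R. Howe and S. T. Lee, \emph{Degenerate principal series representations of $\mathrm{GL}_n(\mathbb C)$ and $\mathrm{GL}_n(\mathbb R)$}, J. Funct. Anal. 166 (1999), 244--309.

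\bibitem[KKKO15]{KKKO15} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. 151 (2015), 377--396.

\bibitem[KKKO18]{KKKO18} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. 31 (2018), 349--426.

\bibitem[KK]{KK} M. Kashiwara and M. Kim, \emph{Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. 155 (2019), 2263--2295.

\bibitem[Ke]{Kel} B. Keller, \emph{The periodicity conjecture for pairs of Dynkin diagrams}, Ann. of Math. 177 (2013), 111--170.

\bibitem[Kn]{Kna} A. W. Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.

\bibitem[KSp]{KSp} A. W. Knapp and B. Speh, \emph{The role of basic cases in classification: theorems about unitary representations applicable to $\mathrm{SU}(N,2)$}, Lecture Notes in Math. 1020, Springer, 1983, 119--160.

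\bibitem[KSt]{KSt} A. W. Knapp and E. M. Stein, \emph{Intertwining operators for semisimple groups II}, Invent. Math. 60 (1980), 9--84.

\bibitem[Kr]{Kra} H. Kraljevi\'c, \emph{Representations of the universal covering group of the group $\mathrm{SU}(n,1)$}, Glasnik Mat. 8 (1973), 23--72.

\bibitem[LM]{LM} E. Lapid and A. M\'inguez, \emph{Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field}, Adv. Math. 339 (2018), 113--190.

\bibitem[LMT]{LMT} E. Lapid, G. Mui\'c and M. Tadi\'c, \emph{On the generic unitary dual of quasisplit classical groups}, Int. Math. Res. Not. (2004), 1335--1354.

\bibitem[Lo]{Lo} C.-H. Lo, \emph{On unitary representations of $p$-adic $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$ of purely bad parity}, arXiv:2610.41742.

\bibitem[MT]{MT} G. Mui\'c and M. Tadi\'c, \emph{Unramified unitary duals for split classical $p$-adic groups; the topology and isolated representations}, Clay Math. Proc. 13 (2011), 375--438.

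\bibitem[Ta]{Tad} M. Tadi\'c, \emph{$\mathrm{GL}(n,\mathbb C)^\wedge$ and $\mathrm{GL}(n,\mathbb R)^\wedge$}, Contemp. Math. 489 (2009), 285--313.

\bibitem[Vo84]{Vog84} D. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984), 141--187.

\bibitem[Vo86]{Vog86} D. Vogan, \emph{The unitary dual of $\mathrm{GL}(n)$ over an archimedean field}, Invent. Math. 83 (1986), 449--505.

\bibitem[Vo87]{Vog87} D. Vogan, \emph{Unitary representations of reductive Lie groups}, Ann. of Math. Stud. 118, Princeton University Press, 1987.

\bibitem[Wa]{Wal} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[WZ]{WZ} K. D. Wong and H. Zhang, \emph{The unitary dual of $U(n,2)$}, arXiv:2401.15660.

\bibitem[Yu]{Yu} S. Yu, \emph{Special unipotent representations and the coadjoint orbit method}, arXiv:2607.20144.

\end{thebibliography}

\end{document}
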